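# Harmonic diffeomorphisms of the ball onto space, and the failure of the quasiconformal Lewy theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a harmonic diffeomorphism of the unit ball of $\mathbb R^n$ onto $\mathbb R^n$, and onto any other convex domain. Thus Radó's theorem fails in every dimension above two. For all sufficiently large $n$ we construct a harmonic quasiconformal self-map of the ball whose differential vanishes at the origin. Thus the quasiconformal Lewy theorem and Pavlović's bi-Lipschitz theorem fail in high dimensions. Both results use a new approximation theorem, which enlarges the image of a harmonic map without creating critical points away from the existing ones.

## 1. Introduction

Let $B$ be the unit ball of $\mathbb R^n$. A map is *harmonic* if its components are, and $J_f=\det Df$. A smooth homeomorphism is *quasiconformal* if $\|Df\|^n\le K|J_f|$ for some $K$.

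### Known results

Three rigidity theorems hold in the plane.

* A harmonic homeomorphism has nonvanishing Jacobian (Lewy [14]).
* There is no harmonic homeomorphism of the disc onto the plane (Radó [18]; Heinz [7] gave a quantitative form).
* A harmonic quasiconformal self-map of the disc is bi-Lipschitz (Pavlović [17]).

For $n\ge3$, Lewy's theorem fails (Wood [19]), and so does the Radó–Kneser–Choquet theorem (Melas [15], Laugesen [13]). Both survive for pluriharmonic maps, by recent work of Kalaj [9], Zhong and Wang [20], and Kalaj and Zhong [11]. For general harmonic maps, two basic questions have, to my knowledge, remained open.

**Question 1.** Is there a harmonic homeomorphism of the unit ball of $\mathbb R^3$ onto $\mathbb R^3$? This question is attributed to H. S. Shapiro; see [6] and [4, Chapter 2].

**Question 2.** Does every harmonic quasiconformal map have nonvanishing Jacobian? Is every harmonic quasiconformal self-map of $B$ bi-Lipschitz? See Astala and Manojlović [1].

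The previous results on Question 2 are all positive. Such self-maps of $B$ are Lipschitz [8, 1], and they are bi-Lipschitz if the Jacobian has no zero [9]. The answer is yes for small distortion [10, 2], for gradient maps in $\mathbb R^3$ [1], and for pluriharmonic maps in every even dimension [20]. Kalaj and Zhu [12] proved that the Jacobian never vanishes when $n=3$, and that entire harmonic quasiregular maps of $\mathbb R^3$ are affine. In higher dimensions they reduced the Jacobian question to homogeneous polynomial maps.

### New results

**Theorem A.** *Let $n\ge3$. Every convex domain $\Omega\subset\mathbb R^n$, including $\Omega=\mathbb R^n$, is the image of $B$ under a harmonic diffeomorphism.*

**Theorem B.** *There is $n_0$ such that the following hold for every $n\ge n_0$.*

1. *Some harmonic polynomial map $\mathbb R^n\to\mathbb R^n$, homogeneous of degree $5$, is a quasiconformal homeomorphism.*
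2. *There is a harmonic quasiconformal homeomorphism $g$ of $B$ onto $B$, smooth on $\overline B$, with $|g(x)|\le C|x|^5$. In particular $Dg(0)=0$, and $g$ is not bi-Lipschitz.*

The value of $n_0$ given by the proof is very large. I do not decide Question 2 for $4\le n<n_0$.

We now state the approximation theorem. Let $D,\Omega\subset\mathbb R^n$ be bounded domains with smooth boundary. Call a harmonic map $f\in C^\infty(\overline D,\mathbb R^n)$ *admissible for $\Omega$* if it maps $\partial D$ diffeomorphically onto $\partial\Omega$ and $Df$ takes inward-pointing vectors to inward-pointing vectors. Then $Z(f)=\{J_f=0\}$ is a compact subset of $D$.

**Theorem C.** *Let $n\ge3$, and let $\Omega_0\Subset\Omega_1$ be bounded smooth domains. Suppose that $\rho:\overline\Omega_1\setminus\Omega_0\to[0,1]$ is smooth, has no critical points, and satisfies $\rho^{-1}(i)=\partial\Omega_i$ for $i=0,1$. Suppose also that at each point there is a vector $v$ with*
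$$d\rho(v)=0,\qquad D^2\rho(v,v)>0 .$$
*Let $f:\overline D\to\mathbb R^n$ be admissible for $\Omega_0$. Let $K\subset D$ be compact, let $G\supset Z(f)$ be open, and let $\eta>0$. Then there is a map $g$, admissible for $\Omega_1$, such that*
$$|g-f|<\eta\ \text{ on }K,\qquad Z(g)\subset G .$$
*If $D=B$ and $\ell\in\mathbb N$ is given, one can also arrange that $g-f=O(|x|^{\ell+1})$.*

The hypothesis asks for just one convex direction on each level set of $\rho$. If $Z(f)$ is empty, one may take $G$ empty.

### Methods

To prove Theorem C, we make the boundary values oscillate rapidly along convex plane curves in a slightly larger hypersurface, keeping their local averages fixed. The phase of the oscillation is a third coordinate, which is constant on those curves. This is where $n\ge3$ is used. The scheme is in the spirit of Nash's corrugations [16] and of constructions of proper holomorphic discs [5, 3]. The main difficulties are to keep the Jacobian nonzero in the boundary layer and to keep the step size from shrinking.

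The polynomial in Theorem B comes from a separate construction with Hurwitz–Radon matrices, given in Section 6.

## 2. A boundary layer

Let $f$ be admissible for $\Omega$. In Euclidean coordinates $y$ on the target, write
$$z=(y_1,y_3,\dots,y_n),\qquad s=y_1 .$$
Suppose that in a box $\{z\in O,\ y_2\in I\}$ the domain $\Omega$ is given by $y_2<\phi(z)$. Let $\Gamma\subset\partial D$ be the preimage of the graph of $\phi$.

Put $d=\phi(z)-y_2$ and fix a box $O'\Subset O$. For small $d_0$, the map $f$ takes a relatively open piece $\mathcal N$ of a collar of $\partial D$ diffeomorphically onto $\{z\in O',\ 0\le d<d_0\}$. We use $(z,d)$ as coordinates on $\mathcal N$.

Let $\nu$ be the inner normal of $\partial D$, and let $\nabla^T$ be the tangential gradient. All gradients are taken in $D$. On $\Gamma$ define
$$\kappa=\frac{|\nabla^Tf_n|}{|\nabla d|}>0,\qquad \beta=\frac{\partial_\nu f_n}{|\nabla^Tf_n|},\qquad \omega=\kappa(1+i\beta),$$
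and regard these as functions of $z$. **As a function on $\Gamma$, $\beta$ depends only on $f_n$.**

For large $\lambda$ set
$$\zeta=re^{i\theta}=\exp\lambda\bigl(iy_n-\omega(z)d\bigr).$$
On functions of the independent variables $(z,r,\theta)$ define
$$X=r\partial_r+\beta\,\partial_\theta,\qquad S=\partial_s+\beta_s\log r\;\partial_\theta .$$
We write $O(\lambda^{-\infty})$ for a quantity that is $O(\lambda^{-M})$ for every $M$.

**Lemma 1.** *Let $H(z,\theta)$ be smooth, real, compactly supported in $z\in O'$, and $2\pi$-periodic with mean zero in $\theta$. Extend it harmonically to a function of $re^{i\theta}$ in the unit disc. Let $H^\lambda$ be the harmonic function in $D$ with boundary values $H(z,\lambda y_n)$ on $\Gamma$ and $0$ elsewhere.*

*(a) We have $|\nabla H^\lambda|=O(\lambda)$. On $\overline D\setminus\mathcal N$, and on each compact subset of $D$, both $H^\lambda$ and $\nabla H^\lambda$ are $O(\lambda^{-\infty})$.*

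*(b) On $\mathcal N$, with the right sides evaluated at $(z,\zeta)$,*
$$\partial_sH^\lambda=SH+\frac{\kappa_s}{\kappa}\log r\;XH+O(\lambda^{-1}),$$
$$\partial_dH^\lambda=-\lambda\kappa\,XH+O\bigl(e(z)\sqrt r\bigr)+O(\lambda^{-1}).$$
*Here $e\ge0$ is continuous and independent of $\lambda$. It vanishes at each $z$ where $H(z,\cdot)$ and all its $z$-derivatives vanish.*

*Proof.* This is a standard boundary layer expansion. First take boundary data $A(z)e^{i\mu y_n}$ with $A\in C_c^\infty(O')$ and $\mu\ge1$. Put $\tau=\mu d$. Write $\Delta$ in the coordinates $(z,d)$ and Taylor expand its coefficients at $d=0$. This gives
$$e^{-i\mu y_n}\,\Delta\, e^{i\mu y_n}\sim\sum_{j\ge0}\mu^{2-j}L_j .$$
The $L_j$ are differential operators in $(z,\tau)$ of order at most two, with coefficients polynomial in $\tau$, and
$$L_0=|\nabla d|^2\partial_\tau^2+2i\langle\nabla d,\nabla f_n\rangle\partial_\tau-|\nabla f_n|^2=|\nabla d|^2(\partial_\tau+\omega)(\partial_\tau-\bar\omega).$$
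Each $L_j$ preserves the class of functions $p\,e^{-\omega\tau}$ with $p$ polynomial in $\tau$. Moreover,
$$L_0(pe^{-\omega\tau})=|\nabla d|^2(p_{\tau\tau}-2\kappa p_\tau)e^{-\omega\tau}.$$
Starting from $v_0=Ae^{-\omega\tau}$, we can therefore solve
$$L_0v_j=-\sum_{i=1}^jL_iv_{j-i},\qquad v_j|_{\tau=0}=0\qquad(j\ge1)$$
uniquely in this class. The coefficients of $v_j$ are obtained by applying linear differential operators to $A$.

Multiply $e^{i\mu y_n}\sum_{j\le M}\mu^{-j}v_j(z,\mu d)$ by a cutoff in $d$ that equals $1$ near $0$. The result has the right boundary values, and its Laplacian is $O(\mu^{1-M})$ uniformly. By the gradient estimate for the Dirichlet problem, it differs from the harmonic extension by $O(\mu^{1-M})$ in $C^1(\overline D)$. The constants involve finitely many derivatives of $A$.

Since $n\ge3$, the derivative $\partial_s$ annihilates $e^{i\mu y_n}$. So the terms with $j\ge1$ contribute $O(1/\mu)$ to the $s$-derivative. The terms with $j\ge2$ contribute $O(1/\mu)$ to the $d$-derivative. The term $j=1$ contributes at most $C\sum_{|\alpha|\le2}|\partial^\alpha A(z)|\,e^{-\kappa\tau/2}$ to it.

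Now write $H=2\operatorname{Re}\sum_{l\ge1}A_l(z)e^{il\theta}$, take $\mu=l\lambda$, and sum. The $A_l$ decay rapidly in every $C^M$ norm, and the leading terms add up to $H(z,\zeta)$. Since $\log r=-\lambda\kappa d$ and $\theta=\lambda y_n+\beta\log r$, the chain rule gives (b). Part (a) follows from the same expansion. ∎

## 3. Pushing the image across a bump

Write $\Omega\prec\Omega'$ if the conclusion of Theorem C, including its last sentence, holds for this pair of domains and all $f,K,G,\eta,\ell$. This relation is transitive.

Say that $\Omega'$ is obtained from $\Omega$ by a *bump* if the two domains agree outside a box as in Section 2, and are given in the box by $y_2<\varphi$ and $y_2<\varphi+\chi^2$, where:

* $0\le\chi\in C_c^\infty(O)$ is not identically zero and vanishes to infinite order at each of its zeros;
* the functions $\varphi^t=\varphi+t\chi^2$ are smooth on $\overline O$ and satisfy $\varphi^t_{ss}<0$ there, for $0\le t\le1$.

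**Proposition 2.** *If $\Omega'$ is obtained from $\Omega$ by a bump, then $\Omega\prec\Omega'$.*

*Proof.* We may assume $G\Subset D$. Fix $O'\Subset O$ containing $\operatorname{supp}\chi$. We pass from $t=0$ to $t=1$ in $\varepsilon^{-2}$ steps of length $\varepsilon^2$, where $\varepsilon^{-2}$ is a large integer chosen in Step 3.

Consider one step. Put $\phi=\varphi^t$ and $\psi=\varphi^{t+\varepsilon^2}$. Let $f$ denote the current map, which is admissible for the domain defined by $\phi$. We suppress the variables $y_3,\dots,y_n$.

**Step 1: the profile.** Set
$$u=a\cos\theta+b\cos2\theta,\qquad U=\varepsilon\chi u,\qquad V=\psi(s+U)-\phi(s),\qquad W=V-\phi_sU .$$
We choose $a$ and $b$ so that $W$ has no Fourier modes of order $0$ or $\pm1$. By Taylor's formula $W=\varepsilon^2\chi^2w$, where
$$w=1+2\varepsilon\chi_su+u^2\int_0^1(1-\tau)\,\psi_{ss}(s+\tau U)\,d\tau .$$
This function is even in $\theta$. At $\varepsilon=0$ it equals $1-ku^2$, where $k=-\phi_{ss}/2>0$. Its mean is then $1-k(a^2+b^2)/2$, and its $\cos\theta$ coefficient is $-kab$. These two expressions have a nondegenerate common zero at $(a,b)=(a_0,0)$, where $a_0=\sqrt{2/k}$.

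For small $\varepsilon$, the implicit function theorem gives the required $a$ and $b$ as smooth functions of $(z,t,\varepsilon)$. Both $U$ and $V$ then have mean zero. The harmonic extensions of $u$ and $w$ to the disc satisfy
$$u=a_0r\cos\theta+O(\varepsilon r),\qquad w=-r^2\cos2\theta+O(\varepsilon r^2),$$
and hence
$$w+ku^2=r^2+O(\varepsilon r^2).\tag{1}$$
These error bounds persist under $\partial_s$, $r\partial_r$ and $\partial_\theta$. Their constants depend only on the bump.

**Step 2: the Jacobian.** Define
$$g=f+U^\lambda e_1+V^\lambda e_2 .$$
On $\Gamma$ we have $g=(\tilde s,\psi(\tilde s),y_3,\dots,y_n)$, where $\tilde s=s+U(z,\lambda y_n)$. On each line where $y_3,\dots,y_n$ are constant, the map $s\mapsto\tilde s$ has derivative $1+O(\varepsilon)$ and fixes the zeros of $\chi$. So $g$ maps $\partial D$ diffeomorphically onto the new boundary.

On $\mathcal N$ we have $(f_1,f_2)=(s,\phi-d)$, and therefore
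$$J_g/J_f=(1+\partial_sU^\lambda)(1-\partial_dV^\lambda)+\partial_dU^\lambda\,(\phi_s+\partial_sV^\lambda).$$
Insert Lemma 1(b). The terms containing $\kappa_s$ cancel in the coefficient of $\lambda$, and we obtain
$$J_g/J_f=1+\lambda\kappa Q+O\bigl(e(z)\sqrt r\bigr)+O(\lambda^{-1}).\tag{2}$$
Here $e$ is continuous and vanishes where $\chi$ does. The constants in (2) may depend on $f$ and $\varepsilon$, but not on $\lambda$. Using $V=\phi_sU+W$, we find
$$\begin{aligned}Q&=(1+SU)\,XV-XU\,(\phi_s+SV)\\&=X(W+kU^2)+SU\cdot XW-XU\cdot SW .\end{aligned}$$

Put $\Lambda=\sup\chi|\beta_s|$. Step 1 and the inequality $r|\log r|\le1$ give
$$|SU|\le C\varepsilon(1+\Lambda),\qquad |XW|\le C\varepsilon^2\chi^2r^2,$$
$$|XU|\le C\varepsilon\chi r,\qquad |SW|\le C\varepsilon^2\chi r(1+\Lambda).$$
Together with (1), this yields
$$Q\ge\varepsilon^2\chi^2r^2\bigl(2-C_1\varepsilon(1+\Lambda)\bigr),$$
where $C_1$ depends only on the bump and on $\sup_{\{\chi>0\}}|\beta|$. Assume for now that
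$$C_1\varepsilon(1+\Lambda)\le1.\tag{3}$$
Then $Q\ge\varepsilon^2\chi^2r^2\ge0$.

Choose $\delta>0$ so that the first error term in (2) is at most $1/4$ wherever $e\sqrt r\le\delta$. Wherever $e\sqrt r\ge\delta$, both $\chi$ and $r$ are bounded below independently of $\lambda$, so $\lambda\kappa Q\to\infty$ uniformly there. Hence $J_g/J_f\ge1/2$ on $\mathcal N$ for large $\lambda$.

By Lemma 1(a), $g\to f$ in $C^1$ on $K$ and on $\overline D\setminus\mathcal N$. So $Z(g)\subset G$ for large $\lambda$. The orientation of the boundary map and the sign of the Jacobian on $\partial D$ are unchanged. Hence $g$ is admissible for the new domain.

**Step 3: one $\varepsilon$ works for all steps.** The components $f_3,\dots,f_n$ never change. Neither do $\Gamma$ and its relatively compact subset $\{\chi>0\}$. So $\beta$ is a fixed function on $\Gamma$, and one constant $C_1$ serves for all steps. The quantity $\Lambda$ changes only because the coordinate $s$ on $\Gamma$ is replaced by $\tilde s$.

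Let $\alpha^t=\chi a_0$, which is comparable to $\chi$. We have
$$\tilde s=s+\varepsilon\alpha^t\cos\theta+\varepsilon^2\chi h,\tag{4}$$
where $h$ and $h_s$ are bounded in terms of the bump alone, and $\theta=\lambda y_n$ does not depend on $s$. Therefore
$$\frac{\partial\tilde s}{\partial s}=1+\varepsilon\alpha^t_s\cos\theta+O(\varepsilon^2),$$
$$\alpha^{t+\varepsilon^2}(\tilde s)=\alpha^t(s)\bigl(1+\varepsilon\alpha^t_s\cos\theta+O(\varepsilon^2)\bigr).$$
The terms of order $\varepsilon$ agree. So at each point of $\Gamma$,
$$\alpha^{t+\varepsilon^2}(\tilde s)\,\Bigl|\frac{\partial\beta}{\partial\tilde s}\Bigr|\le(1+C\varepsilon^2)\,\alpha^t(s)\,\Bigl|\frac{\partial\beta}{\partial s}\Bigr| .$$
There are $\varepsilon^{-2}$ steps. Hence $\Lambda\le C_2\Lambda_0$ throughout, where $\Lambda_0$ is the initial value and $C_2$ depends only on the bump.

Fix $\varepsilon$ at the outset so small that $C_1\varepsilon(1+C_2\Lambda_0)\le1$. Then (3) holds at every step. Choosing the frequencies $\lambda$ successively large proves the proposition, except for the interpolation statement.

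**Step 4: interpolation.** Let $D=B$. Let $\mathcal V$ be the space of restrictions to $\partial B$ of polynomials of degree at most $\ell$, and let $\Pi$ be the $L^2$ projection onto $\mathcal V$. A harmonic function is $O(|x|^{\ell+1})$ exactly when $\Pi$ annihilates its boundary values.

In each step, replace $\tilde s$ in the boundary values of $g$ by
$$Y=\tilde s+\chi(z)\bigl(p+q\,\psi_s(\tilde s)\bigr),\qquad (p,q)\in\mathcal V^2\text{ small}.$$
We need a zero of
$$\Psi(p,q)=\bigl(\Pi[Y-s],\ \Pi[\psi(Y)-\phi(s)]\bigr),$$
where the functions in brackets are extended by zero off $\Gamma$.

By Lemma 1(a), $\Psi(0)=O(\lambda^{-\infty})$. The second derivatives of $\Psi$ are bounded near $0$, uniformly in $\lambda$. Also,
$$\langle D\Psi(0)(p,q),(p,q)\rangle=\int_\Gamma\chi\,\bigl(p+q\,\psi_s(\tilde s)\bigr)^2 .$$
As $\lambda\to\infty$, this quadratic form converges to
$$\int_\Gamma\chi\,\frac1{2\pi}\int_0^{2\pi}\bigl(p+q\,\psi_s(s+U(z,\theta))\bigr)^2\,d\theta .$$
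Where $\chi>0$, the function $\psi_s(s+U)$ is nonconstant in $\theta$, because $\psi_{ss}<0$. So the limit vanishes only if $p=q=0$ on an open set, and hence identically. The limit form is therefore positive definite.

The inverse function theorem, with constants uniform in $\lambda$, now gives a zero $(p,q)=O(\lambda^{-\infty})$. This correction changes the boundary values by $O(\lambda^{-\infty})$ in $C^2$, so it changes $g$ by $O(\lambda^{-\infty})$ in $C^1(\overline B)$. Since $\|Dg\|=O(\lambda)$, the conclusions of Step 2 persist. The correction has the form of the last term in (4), so Step 3 is unaffected. ∎

## 4. Proof of Theorem C

Extend $\rho$ slightly beyond the shell $\overline\Omega_1\setminus\Omega_0$. At any point of the shell, choose Euclidean coordinates with $e_1$ along $v$ and $e_2$ along $\nabla\rho$. In a small box, the nearby level sets are graphs $y_2=\varphi(z)$ with $\varphi_{ss}<0$. The same holds for their $C^2$-small perturbations.

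By compactness there is $\delta>0$ with the following property. Suppose two hypersurfaces are $\delta$-close in $C^2$ to the same level set and agree outside a compact set of diameter at most $\delta$. Then both are such graphs in a common box containing that set.

Use the gradient lines of $\rho$ to identify the shell with $\partial\Omega_0\times[0,1]$, with $\rho$ as second coordinate. Choose smooth functions $b_1,\dots,b_p\ge0$ on $\partial\Omega_0$ with small supports and no common zero, each vanishing to infinite order at its zeros. Put $\chi_i=b_i/(\sum_j b_j^2)^{1/2}$. For a large integer $L$, consider the domains $\Omega_0\cup\{\rho<h\}$ with
$$h=(l+\chi_1^2+\dots+\chi_i^2)/L,\qquad 0\le l<L,\quad 0\le i\le p .$$
They form a chain from $\Omega_0$ to $\Omega_1$.

Take two consecutive members, defined by $h$ and $h+\chi_i^2/L$. If the supports are small and $L$ is large, they differ only inside a box. There they are bounded by graphs $\varphi$ and $\tilde\varphi$ with $\varphi_{ss}<0$ and $\tilde\varphi_{ss}<0$. In this box,
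$$\rho-h-\chi_i^2/L=(y_2-\tilde\varphi)\,E$$
with $E$ smooth and positive. Evaluating at $y_2=\varphi$ gives $\tilde\varphi-\varphi=\chi^2$, where $\chi=\chi_i/\sqrt{LE}$. So each link of the chain is a bump. Proposition 2 and transitivity finish the proof. ∎

## 5. Convex targets

Call a bounded smooth domain *strongly convex* if it is convex and all its principal curvatures are positive.

**Lemma 3.** *Let $p_0$ be smooth, positive and positively $1$-homogeneous on $\mathbb R^n\setminus\{0\}$. Suppose that $D^2p_0$ has a positive eigenvalue at every point. If $\Omega_0=\{p_0<1\}\Subset\Omega_1$ and $\Omega_1$ is strongly convex, then $\Omega_0\prec\Omega_1$.*

*Proof.* Let $p_1<p_0$ be the Minkowski functional of $\Omega_1$. Put
$$\rho=\frac{p_0-1}{p_0-p_1},\qquad p_t=(1-t)p_0+tp_1 .$$
The radial derivative of $\rho$ is positive, and $p_t-1=(p_0-p_1)(\rho-t)$. So on the tangent spaces of $\{\rho=t\}$, the form $D^2\rho$ is a positive multiple of $D^2p_t$.

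Since $D^2p_1$ is nonnegative and nonzero, $D^2p_t$ has a positive direction. The radial vector lies in its kernel, so this direction can be taken tangent to the level set. Apply Theorem C. ∎

**Lemma 4.** *If $g:\overline B\to\mathbb R^n$ is admissible for a convex domain $\Omega$ and $Z(g)\subset\{0\}$, then $g$ is a homeomorphism of $\overline B$ onto $\overline\Omega$.*

*Proof.* The maximum principle gives $g(B)\subset\Omega$. The degree of $g$ over $\Omega$ is $\pm1$, and $J_g$ has constant sign off the origin. So every point of $\Omega\setminus\{g(0)\}$ has exactly one preimage.

Suppose that $g(x_1)=g(0)$ with $x_1\ne0$. Since $g$ is open near $x_1$, the values $g(x)\ne g(0)$ with $x$ near $0$ would have two preimages. This is a contradiction. ∎

**Proof of Theorem A.** After a similarity, assume $\overline B\subset\Omega$. Exhaust $\Omega$ by strongly convex domains $B=\Omega_0\Subset\Omega_1\Subset\cdots$. Starting from $f_0=\mathrm{id}$, Lemmas 3 and 4 give harmonic diffeomorphisms $f_j:\overline B\to\overline\Omega_j$. Each $f_{j+1}$ can be taken as close to $f_j$ as we wish on any compact subset of $B$.

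Given $f_j$ with $j\ge1$, choose $r_j\in(1-1/j,1)$ with $f_j(r_jB)\supset\overline\Omega_{j-1}$, and put $K_j=\frac{1+r_j}2\overline B$. By interior estimates and the stability of embeddings, there is $\eta_j>0$ with the following property. Every harmonic map on $B$ that is within $\eta_j$ of $f_j$ on $K_j$ restricts to a smooth embedding of $r_j\overline B$ whose image contains $\Omega_{j-1}$. Choose $f_{j+1}$ so that
$$|f_{j+1}-f_j|<2^{-j}\min_{i\le j}\eta_i\quad\text{on }K_1\cup\dots\cup K_j .$$

The $f_j$ converge locally uniformly to a harmonic map $f$, and $|f-f_j|\le\eta_j$ on $K_j$ for all $j\ge1$. So $f$ is an injective local diffeomorphism and $f(B)\supset\Omega$. The set $f(B)$ is open and lies in $\overline\Omega$. By convexity it equals $\Omega$. ∎

Applying the same lemmas to $f(x)=\delta x$ with $\ell=1$ shows that Heinz's inequality also fails.

**Corollary 5.** *For $n\ge3$ and $0<\delta<1$, there is a harmonic diffeomorphism $g$ of $\overline B$ onto itself with $g(0)=0$ and $Dg(0)=\delta I$.*

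The next proposition reduces Theorem B to an algebraic construction.

**Proposition 6.** *Let $n\ge3$. Let $P:\mathbb R^n\to\mathbb R^n$ be a harmonic polynomial map, homogeneous of degree $\ell\ge2$, with $J_P\ne0$ off the origin. Then $P$ is a quasiconformal homeomorphism. Moreover, there is a harmonic quasiconformal homeomorphism $g$ of $B$ onto itself, smooth on $\overline B$, with $g=O(|x|^\ell)$.*

*Proof.* By Euler's identity, $P\neq0$ off the origin and $P/|P|$ is a local diffeomorphism of $S^{n-1}$. The sphere is simply connected, so $P/|P|$ is a diffeomorphism. Thus $P$ is a homeomorphism. Its distortion is continuous and $0$-homogeneous off the origin, hence bounded.

Scale $P$ so that $P(\overline B)\subset B$. Then $P(B)=\{p_0<1\}$, where $p_0(y)=|P^{-1}(y)|^\ell$. Since $P$ is harmonic,
$$\sum_iD^2p_0(\partial_iP,\partial_iP)=\Delta(p_0\circ P)=\Delta|x|^\ell>0\qquad(x\ne0).$$
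So Lemma 3 applies. It gives a map $g$, admissible for $B$, with
$$Z(g)\subset\tfrac14B,\qquad |g-P|<\eta\ \text{ on }\tfrac12\overline B,\qquad g-P=O(|x|^{\ell+1}).$$

Interior estimates give $\|Dg-DP\|\le C\eta|x|^\ell$ on $\frac14B$. All singular values of $DP$ are comparable to $|x|^{\ell-1}$. For small $\eta$, the same is then true of $Dg$ on $\frac14B$. Hence $Z(g)=\{0\}$, and the distortion of $g$ is bounded on $\overline B\setminus\{0\}$. By Lemma 4, $g$ is a homeomorphism. ∎

## 6. A harmonic quintic with nonvanishing Jacobian

We now construct, for all large $n$, a map $P$ as in Proposition 6 with $\ell=5$. This will prove Theorem B. The notation in this section is independent of Sections 2–4.

### 6.1 The map

Let $m$ be a large power of $2$. Let $V=\{s\in\mathbb R^m:\sum s_j=0\}$, and let $\pi$ be the orthogonal projection onto $V$. Let $\mathcal S$ be the space of symmetric operators on $V$, with the Hilbert–Schmidt norm.

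By the Hurwitz–Radon theorem, there are a power of two $q$ and a linear map $\gamma$ from $\mathcal S$ to the skew-symmetric $q\times q$ matrices such that
$$\gamma(y)^2=-|y|^2I .$$
Let $N$ be a large multiple of $q$, and let $\gamma(y)$ act block-diagonally on $\mathbb R^N$.

For $x=(x_1,\dots,x_m)\in(\mathbb R^N)^m$ put
$$t_j=|x_j|^2,\qquad \bar t=\frac1m\sum_j t_j,\qquad s=\pi t,\qquad a=\frac N2,\qquad \varepsilon=\frac1{a+3/m}.$$
Write $\partial_j=\partial/\partial t_j$. Define $\mathcal S$-valued quadratic forms in $t$ by
$$f=ss^T-\frac{2\bar t}{a+2/m}\,\pi\operatorname{diag}(s)\pi-\frac{\bar t^{\,2}}{a+1/m}\,\pi,\qquad f_j=f-\varepsilon\,\bar t\,\partial_jf .$$
For $\sigma\ge0$ set
$$P_\sigma(x)=\Bigl(\bigl(\sigma I+\gamma(f_j(t))\bigr)x_j\Bigr)_{j=1}^m .$$
The map $P_0$ is homogeneous of degree $5$. The parameter $\sigma$ is needed only in Section 6.3.

**Lemma 7.** *The maps $x\mapsto f(t)$ and $P_\sigma$ are harmonic.*

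*Proof.* Let $L=\sum_k(t_k\partial_k^2+a\partial_k)$. For any function $h(t)$,
$$\Delta h=4Lh,\qquad \Delta(h\,x_j)=4\bigl((L+\partial_j)h\bigr)x_j .$$
Direct computation gives
$$L(ss^T)=2\pi\operatorname{diag}(s)\pi+2\bar t\pi,\qquad L(\bar ts)=\Bigl(a+\frac2m\Bigr)s,\qquad L\bar t^{\,2}=2\Bigl(a+\frac1m\Bigr)\bar t .$$
Hence $Lf=0$.

The function $h=\partial_jf$ is linear in $t$, and $(L+\partial_j)h=\partial_jLf=0$. Therefore
$$(L+\partial_j)(\bar th)=\Bigl(a+\frac1m\Bigr)h+\frac2m\sum_kt_k\partial_kh=\frac h\varepsilon .$$
Thus $(L+\partial_j)f_j=h-h=0$. ∎

### 6.2 The Jacobian

**Lemma 8.** *If $m$ is large and $N\ge N_0(m)$, then $DP_\sigma(x)$ is invertible for all $\sigma\ge0$ and $x$ with $(x,\sigma)\ne(0,0)$.*

*Proof.* The case $x=0$ is clear. Otherwise, since $P_{c^4\sigma}(cx)=c^5P_\sigma(x)$, we may work at a point where $\bar t=1$. Then $|s|\le m$ and $0\le t_j\le1+|s|$. Put
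$$R^2=\sigma+|s|^2+\varepsilon\sqrt m,\qquad F=\sigma^2+|f|^2,\qquad F_j=\sigma^2+|f_j|^2 .$$
In this proof $C$ denotes an **absolute** constant, and $\varepsilon$ is taken small depending on $m$. Differentials $d$ are taken in $t$.

*Basic bounds.* We have
$$f=ss^T-\varepsilon\pi+O_m(\sqrt\varepsilon)\,(|s|^2+\varepsilon),\tag{5}$$
and
$$|ss^T-\varepsilon\pi|^2=(|s|^2-\varepsilon)^2+(m-2)\varepsilon^2\ge\tfrac12|s|^4+(m-3)\varepsilon^2 .$$
The first and second derivatives of $f-ss^T$ are $O_m(\varepsilon)$, and $R\ge\sqrt\varepsilon$. Hence, in operator norm,
$$\sqrt F\ge R^2/C,\qquad \|df\|\le CR,\qquad \|d^2f\|\le C .$$
It follows that $\|d\log F\|\le C/R$ and $\|d^2\log F\|\le C/R^2$. Also $|f_j-f|\le C\sqrt\varepsilon\,R^2$. So $\sigma^2+|y|^2\ge R^4/C$ for all $y$ on the segment from $f$ to $f_j$. In particular $F_j>0$.

*Comparison of $F_j$ with $F$.* Let $\Theta(y,v)=2\langle y,v\rangle/(\sigma^2+|y|^2)$. For $\eta\in V$, Taylor's formula gives
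$$\begin{aligned}d\log F_j(\eta)&=\Theta\bigl(f-\varepsilon\,df(e_j),\ df(\eta)-\varepsilon\,d^2f(e_j,\eta)\bigr)\\&=d\log F(\eta)-\varepsilon\,d^2\log F(e_j,\eta)+O(\varepsilon^2R^{-3}|\eta|).\end{aligned}$$
For the radial direction, put $\Xi(y)=4|y|^2/(\sigma^2+|y|^2)$. On the same segment, its first and second derivatives are $O(R^{-2})$ and $O(R^{-4})$. By Euler's identity, $d\log F(t)=\Xi(f)\ge0$ and
$$d\log F_j(t)=\Xi(f_j)=\Xi(f)-\varepsilon\,\Xi'(f)\,df(e_j)+O(\varepsilon^2R^{-2}).$$

In both formulas, the term of order $\varepsilon$ is the value at $e_j$ of a linear functional. Its Euclidean norm as a vector indexed by $j$ is therefore the norm of that functional, with no factor $\sqrt m$. The remainders are harmless because $\sqrt m\,\varepsilon/R\le1$. So for $\tau=\mu t+\eta$ with $\mu\in\mathbb R$ and $\eta\in V$,
$$d\log F_j(\tau)=d\log F(\tau)+b_j,\qquad |b|\le C\varepsilon R^{-2}\bigl(R|\mu|+|\eta|\bigr).\tag{6}$$

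*The kernel.* Suppose that $DP_\sigma(x)\xi=0$. Put $\tau_j=2\langle x_j,\xi_j\rangle$ and write $\tau=\mu t+\eta$ as above. The $j$-th block of $P_\sigma$ has squared norm $t_jF_j$. Hence
$$\tau_j+t_j\,d\log F_j(\tau)=0\qquad(1\le j\le m).$$
By (6), this reads $\eta+ct+z=0$, where
$$z_j=t_jb_j,\qquad c=\mu\bigl(1+\Xi(f)\bigr)+d\log F(\eta).$$
Summing the coordinates gives $|c|\le|z|/\sqrt m$. Since $|t|\le\sqrt m\,(1+R)$, we get $|\eta|\le(2+R)|z|$. The definition of $c$ gives $|\mu|\le|c|+C|\eta|/R$. Finally, $|z|\le(1+R)|b|$. Combining these with (6) and $R^2\ge\varepsilon\sqrt m$, we obtain
$$R|\mu|+|\eta|\le C(1+R)^2|b|\le C\bigl(\varepsilon+m^{-1/2}\bigr)\bigl(R|\mu|+|\eta|\bigr).$$
For $m$ large and $\varepsilon$ small, this forces $\tau=0$. Then $(\sigma I+\gamma(f_j))\xi_j=0$ for every $j$. Since $F_j>0$, we conclude that $\xi=0$. ∎

Thus $P_0$ is the required map in dimension $mN$.

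### 6.3 All large dimensions

Fix $m$ as in Lemma 8. We add $l(q-1)$ variables, where $l\ge1$ is arbitrary.

**A harmonic matrix of odd size.** For $y\in\mathcal S$, let $y_0$ be its trace-free part. Since $\dim V\ge3$, the trace $\operatorname{tr}\bigl((ss^T)_0^3\bigr)$ is a positive multiple of $|s|^6$. So for a suitable constant $c_0$, the cubic form $\mathcal C(y)=c_0\operatorname{tr}(y_0^3)-(\operatorname{tr}y)^3$ satisfies
$$\mathcal C(ss^T-\varepsilon\pi)=2|s|^6+\bigl((m-1)\varepsilon-|s|^2\bigr)^3\ge c_m(|s|^2+\varepsilon)^3$$
with $c_m>0$. By (5) and homogeneity, $\mathcal C(f)>0$ for all $x\ne0$ once $N$ is large. Fix such an $N$. From now on constants may depend on $m$, $N$ and $l$.

Take a unit vector $e\in\mathbb R^q$ and put $W=e^\perp$. The map $\iota y=\gamma(y)e$ embeds $\mathcal S$ isometrically in $W$. Let $K(y)$ be the compression of $\gamma(y)$ to $W$. It is skew-symmetric, and for $y\ne0$ its kernel is $\mathbb R\,\iota y$.

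Using the polarization of $\mathcal C$, define a symmetric operator $S(y)$ on $W$, linear in $y$, by
$$\langle S(y)\iota y_1,\iota y_2\rangle=\mathcal C(y,y_1,y_2),\qquad S(y)=0\ \text{ on }(\iota\mathcal S)^\perp .$$
For $x\neq0$, the form $S(f)$ is positive on the kernel of $K(f)$. So $|K(f)\xi|$ is bounded below on the compact set
$$\{(x,\xi):\ |x|=|\xi|=1,\ \langle S(f)\xi,\xi\rangle\le0\}.$$
Consequently, for small $\delta>0$, the matrix $A(x)=K(f)+\delta S(f)$ satisfies
$$\langle A\xi,\xi\rangle>-\tfrac12|A\xi||\xi|\qquad(x\ne0,\ \xi\ne0).\tag{7}$$
Its entries are homogeneous harmonic quartics in $x$. Let $A$ act block-diagonally on $W^l$. By the Cauchy–Schwarz inequality, (7) still holds.

**The new components.** For $w\in W^l$ put
$$T(x,w)=A(x)w+|w|^4w .$$
We claim that $D_wT$ is invertible for $(x,w)\ne0$. For $w=0$ this follows from (7).

For $w\ne0$, put $\sigma=|w|^4$ and $\hat w=w/|w|$. A vector $\xi$ in the kernel satisfies $(A+\sigma)\xi=-4\sigma\langle\hat w,\xi\rangle\hat w$. Hence
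$$0=|(A+\sigma)\xi|^2+4\sigma\langle(A+\sigma)\xi,\xi\rangle\ge|A\xi|^2-3\sigma|A\xi||\xi|+5\sigma^2|\xi|^2,$$
which forces $\xi=0$.

Now consider the homogeneous quintic map
$$H(x,w)=\bigl(P_0(x)+\delta'|w|^4x,\ T(x,w)\bigr),\qquad\delta'>0 .$$
Off the origin, both diagonal blocks of $DH$ are invertible, by Lemma 8 and the claim. If $x=0$, the off-diagonal blocks vanish.

If $x\ne0$, compactness and homogeneity give
$$\|(DP_0(x)+\sigma I)^{-1}\|\le C|x|^{-4}\quad\text{for all }\sigma\ge0,\qquad \|(D_wT)^{-1}\|\le C(|x|+|w|)^{-4}.$$
The off-diagonal blocks have norms at most $4\delta'|w|^3|x|$ and $C|x|^3|w|$. The product of these four bounds is at most $C\delta'$. For small $\delta'$, the Schur complement is therefore invertible. So $J_H\ne0$ off the origin.

**Making the map harmonic.** So far we know only that $\Delta_xH=0$. The operator $\Delta_x$ maps the homogeneous quintics in $(x,w)$ onto the homogeneous cubics. Let $E$ be a linear right inverse. For small $\kappa>0$ put
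$$H_\kappa=(I+\kappa E\Delta_w)^{-1}H .$$
Then $(\Delta_x+\kappa\Delta_w)H_\kappa=\Delta_xH=0$. Since $H_\kappa\to H$ as $\kappa\to0$, the Jacobian of $H_\kappa$ has no zero on the unit sphere when $\kappa$ is small. Hence
$$P(x,w)=H_\kappa(x,\sqrt\kappa\,w)$$
is harmonic, homogeneous of degree $5$, and has $J_P\ne0$ off the origin.

We have now obtained every dimension $n=mN+l(q-1)$, where $l\ge0$ and $N$ is a sufficiently large multiple of $q$. The integers $mq$ and $q-1$ are coprime, so these dimensions include all sufficiently large $n$. Proposition 6 completes the proof of Theorem B. ∎

## References

1. K. Astala, V. Manojlović, *On Pavlović's theorem in space*, Potential Anal. 43 (2015); arXiv:1410.7575.
2. V. Božin, M. Mateljević, *Bounds for Jacobian of harmonic injective mappings in n-dimensional space*, arXiv:1502.00457.
3. B. Drinovec Drnovšek, F. Forstnerič, *Holomorphic curves in complex spaces*, Duke Math. J. 139 (2007).
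4. P. Duren, *Harmonic Mappings in the Plane*, Cambridge University Press, 2004.
5. F. Forstnerič, J. Globevnik, *Discs in pseudoconvex domains*, Comment. Math. Helv. 67 (1992).
6. W. K. Hayman, E. F. Lingham, *Research Problems in Function Theory*, Springer, 2019.
7. E. Heinz, *Über die Lösungen der Minimalflächengleichung*, Nachr. Akad. Wiss. Göttingen (1952).
8. D. Kalaj, *A priori estimate of gradient of a solution to a certain differential inequality and quasiconformal mappings*, J. Anal. Math. 119 (2013).
9. D. Kalaj, *A Lewy-type theorem for pluriharmonic mappings in $\mathbb C^2$ and bi-Lipschitz quasiconformal harmonic maps*, arXiv:2608.11948v2.
10. D. Kalaj, M. Mateljević, *Harmonic quasiconformal self-mappings and Möbius transformations of the unit ball*, Pacific J. Math. 247 (2010).
11. D. Kalaj, D. Zhong, *Local and global invertibility of pluriharmonic mappings*, arXiv:2608.11948 (later version).
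12. D. Kalaj, J.-F. Zhu, *A Lewy theorem for harmonic quasiregular mappings in three-space*, arXiv:2607.04720.
13. R. S. Laugesen, *Injectivity can fail for higher-dimensional harmonic extensions*, Complex Variables Theory Appl. 28 (1996).
14. H. Lewy, *On the non-vanishing of the Jacobian in certain one-to-one mappings*, Bull. Amer. Math. Soc. 42 (1936).
15. A. D. Melas, *An example of a harmonic map between Euclidean balls*, Proc. Amer. Math. Soc. 117 (1993).
16. J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).
17. M. Pavlović, *Boundary correspondence under harmonic quasiconformal homeomorphisms of the unit disk*, Ann. Acad. Sci. Fenn. Math. 27 (2002).
18. T. Radó, *Zu einem Satze von S. Bernstein über Minimalflächen im Großen*, Math. Z. 26 (1927).
19. J. C. Wood, *Lewy's theorem fails in higher dimensions*, Math. Scand. 69 (1991).
20. D. Zhong, Z.-G. Wang, *An all-dimensional Lewy theorem for pluriharmonic mappings via Milnor monodromy*, arXiv:2609.31212.
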